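\documentclass[a4paper,leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Zp}{\Z_{(p)}}
\newcommand{\ee}{\mathfrak e}
\newcommand{\wo}{\widehat\omega}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\noindent{\bf\Large On Kudla's Green function and the heights of special cycles for signature $(n,2)$}
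\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Kudla conjectured that the arithmetic degrees of the special divisors on an orthogonal Shimura variety are the Fourier coefficients of the derivative of an Eisenstein series. Berndt and K\"uhn obtained a modified form of this for the product of two modular curves. We prove the unmodified identity, constant term included, for every maximal lattice of signature $(n,2)$ with $n\ge2$. The main step is an exact formula for the arithmetic volume and for the heights of the special cycles $\cZ(T,\mu)$, $T>0$, in every codimension $r\le n$. No prime is excluded.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{BK1}, \cite{BK2} Berndt and K\"uhn equip the Hecke correspondences on $X(1)\times X(1)$ with Kudla's Green functions, altered near the boundary by means of a cut-off function $\rho$. They show that the arithmetic degrees have the generating series $\mathbb E_2'(\tau,1)+f_\rho(\tau)$, where $\mathbb E_2$ is an Eisenstein series and $f_\rho$ is a modular form depending on the cut-off. This is a modified form of Kudla's conjecture (\cite[\S6]{Ku1}, \cite{Ku2}) for one lattice, $M_2(\Z)$ with the determinant. Here we treat all dimensions.

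Let $L$ be a lattice of signature $(n,2)$, $n\ge1$, with a $\Z$-valued quadratic form $Q$ and bilinear form $(x,y)=Q(x+y)-Q(x)-Q(y)$. We assume that $L$ is \emph{maximal}: $Q$ is integral on no larger lattice. This is the hypothesis under which \cite{AGHMP}, \cite{HMP} construct a model $\M_L$ over $\Z$ of the Shimura variety of $\GSpin(L_\Q)$. It carries special divisors $\cZ(m,\mu)$ for $m>0$, $\mu\in L^\vee/L$, and the line bundle $\wo$ of modular forms of weight one, with the metric
\[
\|z\|^2=-(z,\bar z)/(4\pi e^{\gamma}),\qquad \gamma=-\Gamma'(1).
\]
Put $\Omega=c_1(\wo)$ and $\vol(L)=\int_{\M_L(\C)}\Omega^n$. With $R(x,z)=2|(x,z)|^2/|(z,\bar z)|$, Kudla's Green function is
\[
\Xi(v,z,m,\mu)=\sum_{0\ne x\in\mu+L,\ Q(x)=m}\ \int_v^\infty e^{-2\pi v'R(x,z)}\,\frac{dv'}{v'} .
\]
(On the other connected components one uses the usual twists of $L$.) We put $\cZ(m,\mu)=0$ for $m\le0$ and
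\begin{align}
\widehat Z(v,m,\mu)&=\big(\cZ(m,\mu),\,\Xi(v,z,m,\mu)\big)\qquad\text{for }(m,\mu)\ne(0,0),\notag\\
\widehat Z(v,0,0)&=-\wo+\big(0,\,\Xi(v,z,0,0)-\log v\big).\label{Z0}
\end{align}
For $L=M_2(\Z)$ the last Green function has a logarithmic singularity along the boundary, and the corresponding boundary divisor is included, see \eqref{Z0split}. Kudla's generating series is
\[
\widehat\phi_L(\tau)=\sum_{m,\mu}\widehat Z(v,m,\mu)\,q^m\ee_\mu,\qquad v=\operatorname{Im}\tau,\quad q=e^{2\pi i\tau}.
\]
Arithmetic degrees are given by
\begin{equation}\label{deg}
\wo^n\cdot(\cZ,\Xi)=\hgt(\cZ)+\frac12\int_{\M_L(\C)}\Xi\;\Omega^n,\qquad \wo^{n+1}=\hgt(\M_L),
\end{equation}
where $\hgt$ is the Faltings height with respect to $\wo$, recalled in Section 3.

\medskip\noindent{\bf Main Theorem} (Kudla's conjecture){\bf.}
\emph{Let $L$ be maximal of signature $(n,2)$, with $n\ge2$, or with $n=1$ and $L$ anisotropic. Then}
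\begin{equation}\label{main}
\wo^n\cdot\widehat\phi_L(\tau)=\mathbb E_L'(\tau,0).
\end{equation}

Here and below a prime on a function of $s$ denotes $d/ds$. The Eisenstein series has weight $\kappa=n/2+1$ for the Weil representation of $L^\vee/L$:
\[
\mathbb E_L(\tau,s)=-\psi_L(s)E_L(\tau,s),\qquad
E_L(\tau,s)=\sum_{h\in\Gamma_\infty\backslash{\rm Mp}_2(\Z)}(v^{s/2}\ee_0)|_\kappa h ,
\]
with $\Gamma_\infty$ the full stabilizer of $\infty$. To define $\psi_L$, let $\Rad_p(L)$ be the space of $x\in L/pL$ with $Q(x)=0$ and $(x,\cdot)=0$. Let $t_p(L)$ be its dimension and $d_p=n+2-t_p(L)$. Put $\epsilon_p=0$ if $d_p$ is odd. Otherwise put $\epsilon_p=\pm1$, according as $(L/pL)/\Rad_p(L)$ is split or not. Then
\begin{align}
\zeta_p(L,s)^{-1}&=(1-\epsilon_pp^{-d_p/2-s})\prod_{1\le j<d_p/2}(1-p^{-2j-2s}),\notag\\
\psi_L(s)&=c_L\,\big(2^n|L^\vee/L|\big)^{s/2}\ \prod_{j=2}^{n+2}\pi^{-s/2}\,\Gamma\Big(\frac{j+s}2\Big)\ \prod_p\zeta_p(L,s),\label{psi}
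\end{align}
where the constant $c_L$ is fixed by $\psi_L(0)=\vol(L)$.

The integrals in \eqref{deg} come from the Siegel--Weil formula, so the difficulty lies in the heights. The next two theorems determine them for all maximal $L$ with $n\ge1$.

\medskip\noindent{\bf Theorem A.} \emph{The arithmetic volume is $\hgt(\M_L)=\psi_L'(0)$.}

\medskip For example, if $L$ is unimodular of rank $2k$ and $H_j=1+\frac12+\dots+\frac1j$, then
\[
\frac{\hgt(\M_L)}{\vol(L)}=\frac{n+1}2\log(4\pi e^\gamma)-\frac{\zeta'(1-k)}{\zeta(1-k)}-\frac{H_{k-1}}2-\sum_{j=1}^{k-1}\Big(2\frac{\zeta'(1-2j)}{\zeta(1-2j)}+H_{2j-1}\Big).
\]

For a positive definite $r\times r$ matrix $T$ and $\mu\in(L^\vee/L)^r$, let $[\cZ(T,\mu)]$ be the part of the refined intersection product of the divisors $\cZ(T_{ii},\mu_i)$ on which the moment matrix is $T$ (cf.\ \cite{HM}). It may have vertical components. Let $b_L(T,\mu,s)$ be the limit for $\operatorname{Im}\tau\to\infty$ of the coefficient of $q^T\ee_\mu$ in the Siegel Eisenstein series of genus $r$. It is given explicitly by \eqref{b}.

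\medskip\noindent{\bf Theorem B.} \emph{For $1\le r\le n$, all $T>0$ and all $\mu$ one has}
\[
\hgt[\cZ(T,\mu)]=(-1)^r\,\frac d{ds}\Big(\psi_L(s)\,b_L(T,\mu,s)\Big)\Big|_{s=0}.
\]

\begin{rem}[Earlier work]
Identities of type \eqref{main} are known for Shimura curves \cite{KRY}, for modular curves \cite{DY} and, with automorphic Green functions, for Hilbert modular surfaces of prime discriminant \cite{BBK}. The arithmetic volume of $\mathcal A_2$ is computed in \cite{JP}. For $L=M_2(\Z)$, Chen and Zhu \cite{CZ} have proved the full arithmetic Siegel--Weil formula in genus three. Their work and \cite{BKK} contain Theorems A and B for that lattice.

For general $n$ the closest result is H\"ormann's \cite{Ho}. He obtains the arithmetic volume up to rational multiples of $\log p$, for $p=2$ and for $p^2$ dividing $|L^\vee/L|$. He obtains the heights, essentially for $r\le n-2$, up to such multiples for all $p$ dividing $2|L^\vee/L|$ and all $p$ at which $T$ is non-integral or has non-cyclic discriminant group. Theorems A and B remove these ambiguities. Unitary analogues are in \cite{BH}, \cite{Gu}, \cite{Ch}.

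In codimension $r\ge2$ we determine only the heights. We do not treat the integrals of the Green forms of \cite{GS}, nor the case $r=n+1$, for which see \cite{LZ}.
\end{rem}

\begin{rem}[Method]
We view all these cycles as special cycles for one unimodular lattice, and we work at one prime $p$ at a time. The differences between the two sides of Theorem B turn out to be Fourier coefficients of modular forms. By induction on $t_p$, these forms are supported on indices so degenerate that the forms vanish (Proposition \ref{vanish}). No vertical multiplicity is ever computed.

Induction by Borcherds products, modulo logarithms of primes, comes from \cite{BBK} and \cite{Ho}. The idea of killing an error term by modularity is from W.~Zhang's proof of the arithmetic fundamental lemma \cite{Zh}. Division by theta series is used as in \cite{YZZ}, \cite{HM}. Proposition \ref{green} follows \cite{Ku1}, \cite{ES}. Proposition \ref{const} is the direct calculation of the constant term asked for in \cite{BK2}.
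\end{rem}

\section{Eisenstein series and their coefficients}

We call a rational quadratic space $V$ of signature $(n,2)$, $n\ge1$, \emph{exceptional} if its Witt index is $n$. This means that $n=1$ and $V$ is isotropic, or that $V=M_2(\Q)$.

Let $T>0$ be of size $r\le n$, and let $\varphi=\otimes\varphi_\ell$ be a Schwartz function on $(V\otimes\A_f)^r$. Let $H$ be the hyperbolic plane over $\Z_\ell$. For an integer $s\ge0$, extend $\varphi_\ell$ to $(V_\ell\oplus H^s_\Q)^r$ by the characteristic function of $H^{sr}$, multiply by the self-dual measure, and push forward under $x\mapsto\frac12((x_i,x_j))$. Let $w_\ell(T,\varphi_\ell,s)$ be the density at $T$ of the result, the half-integral matrices having volume one. It is a Laurent polynomial in $\ell^{-s}$. We put
\begin{equation}\label{b}
b_V(T,\varphi,s)=(-1)^r\det(2T)^{\frac{n+1-r+s}2}\prod_{j=n+3-r}^{n+2}\frac{2^{1-s/2}\,\pi^{(j+s)/2}}{\Gamma((j+s)/2)}\ \prod_\ell w_\ell(T,\varphi_\ell,s),
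\end{equation}
and write $b_L(T,\mu,s)$ if $\varphi$ is the characteristic function of $\mu+\widehat L^r$. This is the classical formula for the limit of the Fourier coefficient. We use that interpretation only for $r=1$.

Write $E_L(\tau,s)=\sum a(v,m,\mu,s)q^m\ee_\mu$. Put $b_L(m,\mu,s)=0$ for $m\le0$, and let $\mathbf 1_0$ be $1$ for $(m,\mu)=(0,0)$ and $0$ otherwise. If $L_\Q$ is not exceptional, then \cite[\S2]{Ku1}
\begin{equation}\label{limits}
\begin{gathered}
a(v,m,\mu,0)=\mathbf 1_0+b_L(m,\mu,0),\\
\lim_{v\to\infty}\big(a'(v,m,\mu,0)-\tfrac12\mathbf 1_0\log v\big)=b_L'(m,\mu,0).
\end{gathered}
\end{equation}
For $L=M_2(\Z)$ this remains true for $m\ne0$.

\medskip
From now on $U$ is an even unimodular lattice of signature $(N,2)$, $N\ge10$, and rank $2k=N+2$. The letter $\Lambda$ denotes a positive definite lattice over $\Z$ or $\Zp$, with integral quadratic form, of rank $r\le N$. We put $n(\Lambda)=N-r$. If $T$ is the moment matrix of a basis, we put $\det\Lambda=\det(2T)$ and
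\[
B(\Lambda,\phi,s)=(-1)^r\psi_U(s)\,b_{U_\Q}(T,\phi,s).
\]
We omit $\phi$ if it is the characteristic function of $\Hom(\Lambda,\widehat U)$.

Let $\lambda\in(\Lambda^\vee)^{r'}$, and let $y_1,\dots,y_{r'}$ be vectors orthogonal to $\Lambda$ with moment matrix $T'>0$. The lattice spanned by $\Lambda$ and the $y_i+\lambda_i$ depends only on $T'$ and the class $\mu$ of $\lambda$ modulo $\Lambda^{r'}$. We call it $\Lambda_{T',\mu}$. Its determinant is $\det\Lambda\cdot\det(2T')$, and Fubini's theorem gives
\begin{equation}\label{fubini}
w_\ell(\Lambda_{T',\mu},\phi\otimes\varphi,s)=|\det\Lambda|_\ell^{-r'/2}\int\phi(\iota)\;w_\ell^{\iota}\big(T',\varphi(\,\cdot+\iota\lambda)\big)\,d\iota .
\end{equation}
Here $\iota$ runs over the isometric embeddings of $\Lambda$ into $(U_\ell\oplus H^s)_\Q$, the density $w^\iota_\ell$ is taken in the complement of $\iota\Lambda$, and $\int\phi\,d\iota=w_\ell(\Lambda,\phi,s)$.

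By Witt's theorem over $\Z_p$, the primitive embeddings of $\Lambda$ into $U_p\oplus H^s$ form at most one orbit of the orthogonal group. By Hensel's lemma their measure is found by counting modulo $p$. For $r\ge1$ the count \cite[\S1.3]{Ki} gives
\begin{equation}\label{prim}
(1-p^{-k-s})(1+\epsilon p^{-d/2-s})\prod_{d/2<j<k}(1-p^{-2j-2s}),\qquad d=2k-r-t_p(\Lambda),
\end{equation}
where $\epsilon\in\{0,\pm1\}$ is the type of $(\Lambda/p\Lambda)/\Rad_p(\Lambda)$.

Every maximal $L$ embeds primitively in some $U$, by Nikulin's theorem.

\begin{lem}\label{Bpsi}
Let $L\subset U$ be maximal of signature $(n,2)$, $n\ge1$, and let $\Lambda=L^\perp$. Then $\Lambda$ is maximal, $t_p(\Lambda)=t_p(L)\le2$, and $B(\Lambda,s)$ is a constant multiple of $\psi_L(s)$. For $T>0$ of size $r'\le n$ one has
\[
B(\Lambda_{T,\mu},s)=(-1)^{r'}B(\Lambda,s)\,b_L(T,\mu,s).
\]
\end{lem}

\begin{proof}
The discriminant forms of $L$ and $\Lambda$ are opposite. We identify the two groups. Maximality means that the discriminant form is anisotropic, so $\Lambda$ is maximal. Hence $Q/p$ induces an anisotropic form on $\Rad_p(\Lambda)$, and $t_p(\Lambda)\le2$.

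The spaces $L/pL$ and $\Lambda/p\Lambda$ are orthogonal complements in the split space $U/pU$. So they have the same radical and the same type. All embeddings of $\Lambda$ are primitive, and \eqref{prim} becomes
\begin{equation}\label{local}
w_p(\Lambda,s)=\zeta_p(L,s)/\zeta_p(U,s).
\end{equation}
Now compare \eqref{psi} with \eqref{b}. The last claim follows from \eqref{fubini}, whose integrand is constant, and the product formula.
\end{proof}

For the rest of this section fix $p$, write $t=t_p$, and let $\Lambda$ be a $\Zp$-lattice. Let $D=\Lambda^\vee/\Lambda$, with the form $\bar Q=-Q\bmod\Zp$. An \emph{index} is a pair $(m,\mu)\in\Q_{\ge0}\times D$ with $m\equiv\bar Q(\mu)$. For a $\Q$-valued Schwartz function $\varphi$ on $\Lambda\otimes\A_f^p$ put
\[
\theta_\mu(\tau,\varphi)=\sum_{\lambda\in\mu+\Lambda}\varphi(\lambda)\,q^{Q(\lambda)} .
\]

\begin{defn}
Let $F_\mu=\sum_mF(m,\mu)q^m$, $\mu\in D$, be formal series, supported on indices with bounded denominators. The family $F$ is \emph{$\Lambda$-modular} if, for every $\varphi$, the series $\sum_\mu F_\mu\theta_\mu(\tau,\varphi)$ is a holomorphic modular form of weight $k$ on some $\Gamma(M)$ with $p\nmid M$.
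\end{defn}

\begin{rem}\label{contract}
Let $\widetilde F$ be a holomorphic modular form of weight $k-r/2$ for the Weil representation of $D\oplus D'$, with $p\nmid|D'|$. Then $(\widetilde F_{\mu+\mu'})_{\mu\in D}$ is $\Lambda$-modular for each $\mu'\in D'$. Indeed, the $\theta_\mu$ come from a theta series for $D(-1)\oplus D''$ with $p\nmid|D''|$. Contraction over $D$ leaves a form for $D'\oplus D''$, whose level is prime to $p$.
\end{rem}

\begin{prop}\label{vanish}
Let $F$ be $\Lambda$-modular. If $F(m,\mu)=0$ whenever $m>0$ and $t(\Lambda_{m,\mu})\le t(\Lambda)$, then $F=0$.
\end{prop}

\begin{proof}
{\bf Step 1.} Fix $\tau_0$ in the upper half plane and representatives $\lambda_\nu\in\Lambda^\vee$ of the classes $\nu\in D$. Let $\varphi_\nu$ be the characteristic function of a compact open neighbourhood of $\lambda_\nu$ in $\Lambda\otimes\A_f^p$. As these neighbourhoods shrink, the matrix $\Theta=(\theta_\mu(\tau,\varphi_\nu))$ tends at $\tau_0$ to an invertible diagonal matrix. So we may assume that $\Theta(\tau_0)$ is invertible.

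The row ${}^tF\Theta$ consists of modular forms. Hence $F$ is the expansion of a meromorphic function which is regular at $\tau_0$. As $\tau_0$ was arbitrary, $F$ is holomorphic. For a suitable $M$ prime to $p$, each $h\in\Gamma(M)$ fixes ${}^tF\Theta$ and acts on all columns of $\Theta$ by the Weil representation of $D(-1)$, up to a common scalar of absolute value one. Thus, up to such scalars, $F$ transforms under $\Gamma(M)$ in weight $\kappa=k-r/2>0$ by the Weil representation of $D$. In particular
\[
W(\tau)=v^\kappa\sum_\mu|F_\mu(\tau)|^2
\]
is $\Gamma(M)$-invariant. Also, each $F_\mu$ transforms in weight $\kappa$ under some congruence subgroup. So a linear combination of rational translates of the $F_\mu$ vanishes if it is constant.

{\bf Step 2.} Suppose $m>0$ and $F(m,\mu)\ne0$. Then $\Rad_p(\Lambda_{m,\mu})$ is not contained in $\Lambda/p\Lambda$. So it contains $y+\lambda$ for some representative $\lambda$ of $\mu$. This means
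\begin{equation}\label{degenerate}
\mu=p\nu,\qquad m\equiv p^2\bar Q(\nu)\bmod p\Zp\qquad\text{for some }\nu\in D.
\end{equation}
For $\mu\notin pD$ the function $F_\mu$ is therefore constant, hence zero.

Choose $h\in\Gamma(M)$ congruent to $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ modulo a high power of $p$. It acts by the Fourier transform on $D$, up to a scalar. So the Fourier transform of $F$ is also supported on $pD$. Hence $F_{\mu+\beta}=F_\mu$ for all $\beta\in(pD)^\perp=D[p]$.

Assume now $F\ne0$. If $F_\mu\ne0$, comparing exponents gives $\bar Q(\mu+\beta)=\bar Q(\mu)$. As $\mu$ is orthogonal to $\beta$, we get $\bar Q(\beta)=0$ for all $\beta\in D[p]$. Therefore $p^2\bar Q(\nu)\bmod p$ depends only on $p\nu$. By \eqref{degenerate}, the positive exponents occurring in a given $F_\mu$ are all congruent modulo $p\Zp$.

{\bf Step 3.} There are thus an integer $M'$ prime to $p$ and roots of unity $\xi_\mu$ such that $F_\mu(\tau+M'/p)-\xi_\mu F_\mu(\tau)$ is constant, hence zero. So $W$ is invariant under the group generated by $\Gamma(M)$ and the translation by $M'/p$. This group contains an element of trace $2+MM'/p$, no positive power of which is integral. It contains the lattice $\Gamma(M)$ with infinite index and so is not discrete. Being Zariski dense, it is dense in $\SL_2(\R)$. Hence $W$ is constant. But $W\sim cv^\kappa e^{-4\pi m_0v}$ for $v\to\infty$, with $c>0$ and $m_0$ the least exponent of $F$. This is a contradiction.
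\end{proof}

\section{Heights and the boundary}

We recall the following from \cite[\S4]{AGHMP} and \cite[\S\S6, 9]{HMP}. The stack $\M=\M_U$ is smooth over $\Z$. It carries the Kuga--Satake abelian scheme $A$, of dimension $g$ say, whose homology is modelled on the Clifford algebra $C(U)$. The usual polarization, formed with two orthogonal vectors with $Q=-1$, is principal, and $\M\to\mathcal A_g$ is finite. The bundle $\omega$ is an isotropic line in a self-dual quadratic bundle with connection $\mathbf V\subset{\rm End}(H_1^{\rm dR}(A))$. The Kodaira--Spencer map identifies the tangent bundle with $\Hom(\omega,\omega^\perp/\omega)$. Special endomorphisms of $A$ form positive definite lattices and give horizontal sections of $\omega^\perp$.

Let $\cZ(\Lambda)$ be the stack of isometric maps from $\Lambda$ to the special endomorphisms. It is finite and unramified over $\M$. In rank one it is \'etale locally a Cartier divisor. The obstruction to deforming a special endomorphism to first order is its pairing with $\omega$, so the normal bundle of this divisor is $\omega^{-1}$ \cite[\S6.5]{HMP}.

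A basis of $\Lambda$ exhibits $\cZ(\Lambda)$ as an open and closed part of a fibre product of $r$ such divisors. Let $[\cZ(\Lambda)]$ be the corresponding part of their refined intersection product. It is a class of dimension $n(\Lambda)+1$ on $\cZ(\Lambda)$. By \cite[Proposition 6.1]{Fu} it is the component of this dimension of $c(\omega^{-1})^r\cap s(\cZ(\Lambda),\M)$, where $s$ is the Segre class. So it does not depend on the basis.

The generic fibre of $\cZ(\Lambda)$ is a union of Shimura varieties for the complement of $\Lambda$ in $U_\Q$. For Kudla's weighted cycles $Z(\Lambda,\phi)$, Siegel's mass formula reads
\begin{equation}\label{siegel}
\int_{Z(\Lambda,\phi)}\Omega^{n(\Lambda)}=B(\Lambda,\phi,0)
\end{equation}
(see \cite[Theorem I]{Ku1} and \cite{Ho}). Volumes and heights on a covering of $\M$ are always divided by its degree.

\begin{lem}\label{hodge}
Let $\mathcal E=\det({\rm Lie}\,A)^\vee$, with $\|\alpha\|^2=(2\pi)^{-g}|\int_A\alpha\wedge\bar\alpha|$. Then $\omega^g\cong\mathcal E^2$, isometrically for the metric $|(z,\bar z)|$ on $\omega$.
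\end{lem}

\begin{proof}
A local generator $z$ of $\omega$ has kernel and image $F^0H_1^{\rm dR}(A)=({\rm Lie}\,A^\vee)^\vee$. It gives an isomorphism ${\rm Lie}\,A\to({\rm Lie}\,A^\vee)^\vee$, whose determinant generates $\mathcal E^2$. Over $\C$ the operator $z+\bar z$ has square $(z,\bar z)$, so its determinant has absolute value $|(z,\bar z)|^g$. The factor $(2\pi)^{2g}$ coming from $H_1(A,\Z)=2\pi iH^1(A^\vee,\Z)$ cancels the two factors $(2\pi)^{-g}$.
\end{proof}

So $\omega$ extends to an ample $\Q$-line bundle on the minimal compactification $\M^*$, the normalization of $\mathcal A_g^*$ in $\M$. By \cite[\S5.2]{MP} the boundary strata of $\M^*$ are flat over $\Z$, so \emph{the boundary has dimension at most one in every fibre}. Over $\Zp$ the same holds with level prime to $p$, and the prime-to-$p$ Hecke action extends.

Choose Siegel modular forms $f_i$ of a weight $w$ without common zero on $\mathcal A_g^*(\C)$, and put $u=\frac1{gw}\log\sum\|f_i\|^2$. Then $\|\cdot\|_{\rm FS}=e^{-u}\|\cdot\|$ is a Fubini--Study metric on $\omega$, and $u\to\infty$ at the boundary. On Siegel's fundamental domain $\sum|f_i|^2$ is bounded above and below. The $f_i$ are bounded on a neighbourhood of fixed radius of this domain, so by Cauchy's estimates the $df_i$ are bounded on it for the invariant metric. So is $d\log\det{\rm Im}\,Z$. Hence $du$ and $\Omega_{\rm FS}$ are bounded with respect to $\Omega$. In particular $u$ grows at most like the distance, and by reduction theory it is integrable on every Shimura subvariety.

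Let $\chi$ be smooth, with $\chi(x)=x$ for $x\le0$ and $\chi$ constant for $x\ge1$. The metrics $\|\cdot\|_j=e^{j+\chi(u-j)}\|\cdot\|_{\rm FS}$ are smooth on $\M^*$ and equal $\|\cdot\|$ where $u<j$. Their curvatures are uniformly bounded with respect to $\Omega$.

\begin{defn}
Let $Y$ be a cycle of dimension $d+1$ on $\M$ whose generic fibre is a combination of Shimura subvarieties, and let $\overline Y$ be its closure in $\M^*$. Put
\[
\hgt(Y)=\lim_{j\to\infty}\hgt_j(\overline Y)=\hgt_{\rm FS}(\overline Y)-\sum_{i=0}^d\int_{Y(\C)}u\;\Omega^i\,\Omega_{\rm FS}^{d-i}.
\]
\end{defn}

This is the usual height for such metrics, as in \cite{Kue}, \cite{BKK}. The limit exists by dominated convergence. For the same reason, any other smooth approximation of the metric gives the same limit, provided its curvatures are uniformly bounded and its logarithmic errors have an integrable majorant. Cycles on stacks finite over $\M$ are first pushed forward.

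\begin{lem}\label{induction}
Let $Y$ be integral of dimension $d+1$ and finite over $\M$. Assume that $Y$ is vertical, or that its generic fibre is a component of the Shimura variety of a non-exceptional subspace of $U_\Q$. Assume also that $d\ge2$ or that $Y$ is proper. If $\Psi$ is a rational section of $\omega^c$ on $Y$ with $\log\|\Psi\|$ integrable, then
\[
c\,\hgt(Y)=\hgt({\rm div}\,\Psi)-\int_{Y(\C)}\log\|\Psi\|\;\Omega^d .
\]
\end{lem}

\begin{proof}
The boundary of $\overline Y$ contains no divisor. Indeed, it is empty, or it has codimension at least two in the generic fibre and dimension at most $1<d$ in the special fibres. So the formula holds for each $\|\cdot\|_j$, and dominated convergence applies.
\end{proof}

\begin{lem}\label{proper}
If $n(\Lambda)=0$, or if $n(\Lambda)=1$ and the complement of $\Lambda$ in $U_\Q$ is not exceptional, then $\cZ(\Lambda)$ is proper.
\end{lem}

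\begin{proof}
We work over $\Zp$. The stack is empty unless $\Lambda$ embeds in $U\otimes\Q_\ell$ for all $\ell\ne p$. If it does, the complement is anisotropic for some $\ell\ne p$. In the first case this is because $-\det\Lambda$ is not a square. In the second, an indefinite division quaternion algebra ramifies at two primes at least. The $\ell$-adic monodromy of $A$ on $\cZ(\Lambda)$ lies in the $\GSpin$ group of this complement, which has no unipotent element $\ne1$. So $A$ has potentially good reduction along every discrete valuation, and $\M\to\mathcal A_g$ is finite.
\end{proof}

Rational equivalences between cycles of dimension $n(\Lambda)+1$ on $\cZ(\Lambda)$ take place on vertical substacks. By the last two lemmata, $\hgt[\cZ(\Lambda)]$ is well defined.

\begin{lem}\label{reduce}
Let $L$ and $\Lambda$ be as in Lemma \ref{Bpsi}. Then $[\M_L]$ pushes forward to $[\cZ(\Lambda)]$, and $[\cZ(T,\mu)]$ to $[\cZ(\Lambda_{T,\mu})]$. Moreover $B(\Lambda,s)=\psi_L(s)$.
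\end{lem}

\begin{proof}
By \cite[\S\S4.4--4.5]{AGHMP} there is a finite map $\M_L\to\cZ(\Lambda)$, compatible with $\wo$, under which $\cZ(m,\mu)$ is the pull-back of $\cZ(\Lambda_{m,\mu})$. As $d_p\ge1$, the lattice $L_p$ contains a vector of unit norm. The reflection in it fixes $\Lambda$, so ${\rm SO}(U_p)$ is transitive on the embeddings of $\Lambda$. Hence the map is an isomorphism on generic fibres, and \eqref{siegel} gives $B(\Lambda,0)=\vol(L)$. By the projection formula, it remains to show that $\cZ(\Lambda)_{\F_p}$ has dimension at most $n$. We use an argument of Ogus, cf.\ \cite[\S7]{HMP}.

Let $x$ be an $\overline\F_p$-point and $\mathcal R=\Rad_p(\Lambda)\otimes\overline\F_p$. If $\Lambda\otimes\overline\F_p\to\omega_x^\perp/\omega_x$ is injective, the tangent space at $x$ has dimension $n$. Otherwise its kernel lies in $\mathcal R$, and we claim that $\omega_x$ lies in the image of $\mathcal R$ in $\mathbf V_x$. This is clear if $\mathcal K=\ker(\mathcal R\to\mathbf V_x)$ is zero.

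Suppose $\mathcal K\ne0$. As $\Lambda$ is maximal, no vector of $\Lambda\setminus p\Lambda$ is divisible by $p$ in the crystalline realization $\mathbf V_{{\rm crys},x}$. So $\mathcal K$ contains no $\F_p$-rational vector $\ne0$ and is not stable under the Frobenius $\sigma$. Choose $e\in\sigma^{-1}\mathcal K\setminus\mathcal K$. The crystalline Frobenius fixes $\Lambda$, so it maps a lift of $e$ into $p\mathbf V_{{\rm crys},x}$. By Mazur's description of the Hodge filtration, the image of $e$ spans $\omega_x$. This proves the claim.

Now let $S$ be a smooth subvariety consisting of such points, on which the image of $\mathcal R$ has constant rank. This image is a horizontal subbundle of rank at most two containing $\omega$. The Kodaira--Spencer isomorphism gives $\dim S\le1\le n$.
\end{proof}

\section{Kudla's Green function integral}

We write $\langle f\rangle$ for the mean value of $f$ on $\M_L(\C)$ with respect to $\Omega^n$.

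\begin{prop}\label{green}
If $L_\Q$ is not exceptional, or if $L=M_2(\Z)$ and $m\ne0$, then
\[
\tfrac12\big\langle\Xi(v,\cdot,m,\mu)-\mathbf 1_0\log v\big\rangle=b_L'(m,\mu,0)-a'(v,m,\mu,0).
\]
\end{prop}

\begin{proof}
The operator $-2iv^2\partial_{\bar\tau}$ maps $E_L(\tau,s)$ to $\frac s2\sum_h(v^{1+s/2}\ee_0)|_{\kappa-2}h$. In the non-exceptional case, the Siegel--Weil formula \cite[\S\S2, 4]{Ku1} identifies the last sum at $s=0$ with the mean value of the Siegel theta series. Comparing coefficients, we get
\begin{equation}\label{SW}
\Big\langle\sum_{x\in\mu+L,\ Q(x)=m}e^{-2\pi vR(x,\cdot)}\Big\rangle=2v\,\partial_va'(v,m,\mu,0).
\end{equation}

For $L=M_2(\Z)$ and $m\ne0$ we check \eqref{SW} by unfolding, as in \cite{BK2}. The matrices of determinant $m$ form $\sigma_1(|m|)$ cosets of $\SL_2(\Z)$. One has $R=|m|\cosh d-m$, where $d$ is the distance from $z_1$ to a point determined by $x$ and $z_2$. So the left side is
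\[
\frac3\pi\cdot2\sigma_1(|m|)\cdot2\pi\int_0^\infty e^{-2\pi v(|m|\cosh\varrho-m)}\sinh\varrho\,d\varrho=\frac{6\sigma_1(|m|)}{\pi|m|v}\,e^{-2\pi(|m|-m)v}.
\]
This is $1/v$ times the coefficient of $q^m$ in $\sum_h{\rm Im}(h\tau)^w$ at $w=1$, as required.

Now subtract the term $x=0$ in \eqref{SW}, integrate against $dv/v$, and use \eqref{limits}. All terms are positive, so the integrals may be interchanged.
\end{proof}

There remains $L=M_2(\Z)$, $m=0$. Here $\M_L$ classifies pairs of elliptic curves. The section $\Delta(z_1)\Delta(z_2)$ of $\omega^{12}$ vanishes exactly on the boundary, and its Green function is
\[
g_0=-\log\big((4\pi e^{-\gamma}y_1y_2)^{12}\,|\Delta(z_1)\Delta(z_2)|^2\big).
\]
Adding $1/(4\pi v)$ times the boundary to \eqref{Z0} gives the class used in the Main Theorem,
\begin{equation}\label{Z0split}
\widehat Z(v,0,0)=-\Big(1-\frac3{\pi v}\Big)\wo+\Big(0,\ \Xi(v,z,0,0)-\log v-\frac{g_0}{4\pi v}\Big).
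\end{equation}

\begin{prop}\label{const}
For $L=M_2(\Z)$ one has $a(v,0,0,0)=1-3/(\pi v)$. The function in \eqref{Z0split} is integrable, with mean value $-2a'(v,0,0,0)$.
\end{prop}

\begin{proof}
Put $\zeta^*(w)=\pi^{-w/2}\Gamma(w/2)\zeta(w)$ and
\[
E^*(z,w)=\zeta^*(2w)\sum_h{\rm Im}(hz)^w,\qquad P(w)=\frac{v^{-w}}{w\,\zeta^*(2w)},\qquad\text{so that }P(1)=\frac6{\pi v}.
\]
An integral matrix of rank one is $j\,e_1{}^te_2$ with $j\ge1$ and primitive columns $e_1,e_2$, unique up to a common sign. For it, $2R=j^2/({\rm Im}(h_1z_1)\,{\rm Im}(h_2z_2))$, where $h_i$ is the coset given by $\pm e_i$. The exponential integral has Mellin transform $\Gamma(w)/w$. Hence
\[
\Xi(v,z,0,0)=\frac1{2\pi i}\int_{{\rm Re}\,w=2}2P(w)\,E^*(z_1,w)E^*(z_2,w)\,dw .
\]
Move the line to ${\rm Re}\,w=3/4$. There the integrand is $O((y_1y_2)^{3/4}e^{-|w|})$ on the fundamental domain, and $E^*(\cdot,w)$ has mean value zero. So the shifted integral is an integrable function of mean value zero. By Kronecker's limit formula,
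\[
E^*(z,w)=\frac1{2(w-1)}+\frac12\big(\gamma-\log(4\pi y|\eta(z)|^4)\big)+O(w-1).
\]
So the residue at $w=1$ is $g_0/(4\pi v)+c(v)$, with $c(v)=\frac12\big(\frac{dP}{dw}(1)+(\gamma-\log4\pi)P(1)\big)$.

On the other hand, $E_L(\tau,s)=\frac{2i}w\,\partial_\tau E^*(\tau,w)/\zeta^*(2w)$ with $w=1+s/2$. Its constant term is $v^{w-1}+(1-w)\zeta^*(2w-1)P(w)$. One has $\zeta^*(2w-1)=\frac1{2(w-1)}+\frac12(\gamma-\log4\pi)+O(w-1)$. This gives the stated value at $s=0$, and $2a'(v,0,0,0)=\log v-c(v)$.
\end{proof}

\section{Heights of the special cycles}

\begin{thm}\label{heights}
For every $\Z$-lattice $\Lambda$ of rank at most $N$ one has $\hgt[\cZ(\Lambda)]=B'(\Lambda,0)$.
\end{thm}

We need three results on a weakly holomorphic form $f=\sum c(m)q^m$ of weight $1-n/2$ for the dual Weil representation of an even lattice of signature $(n,2)$. The coefficients $c(m)$ are functions on the discriminant group, viewed as Schwartz functions. Let $\Phi(f)$ be the regularized theta lift.

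\begin{itemize}
\item[(B1)] (\cite[Theorem 3.1]{Bo}, \cite{Mc}.) A finite sum $\sum_{m\le0}c(m)q^m$ with even $c(m)$ is the beginning of such an $f$ if and only if it pairs to zero with all holomorphic forms of weight $n/2+1$. Both spaces of forms have bases with integral coefficients.
\item[(B2)] (\cite[Theorem A]{HMP}.) Let $f$ be integral. After replacing $f$ by a multiple, there is a rational section $\Psi$ of $\omega^{c(0,0)}$ with $-2\log\|\Psi\|=\Phi(f)$ and ${\rm div}\,\Psi=\sum_{m>0,\mu}c(-m,\mu)\cZ(m,\mu)$. This holds on the integral model, at all primes where the lattice is maximal and no level is imposed.
\item[(B3)] (\cite[Theorem II, \S\S2--3]{Ku1}.) If the quadratic space $V$ is not exceptional, then $\frac12\Phi(f)$ is integrable on the Shimura variety, with mean value $\sum_{m>0}b_V'(m,c(-m),0)$.
\end{itemize}

\begin{proof}
The logarithms of the primes are linearly independent over $\Q$. So it suffices to prove the identity, for each $p$, in the $\Q$-vector space
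\[
\R_{(p)}=\R\Big/\sum_{\ell\ne p}\Q\log\ell .
\]
We fix $p$, write $\equiv$ for equality in $\R_{(p)}$, and put $t=t_p$. Lemma \ref{induction} holds over $\Zp$ in this sense.

\medskip\noindent{\bf Step 1. The error term.}
Let $\Lambda$ be a $\Zp$-lattice, and let $\phi$ be a $\Q$-valued Schwartz function on $\Hom(\Lambda,U\otimes\A_f^p)$. At $p$ we use the characteristic function of $\Hom(\Lambda,U_p)$ and call its density $\alpha(\Lambda,s)$. Let $C(\Lambda,\phi)$ be the value at $s=0$ of $B(\Lambda,\phi,s)$ with this factor omitted. As a function of $\phi$, it is an invariant positive measure on the space $X_\Lambda$ of isometric embeddings of $\Lambda$ into $U\otimes\A_f^p$. By the product formula it does not depend on the basis of $\Lambda$.

Let $B^\Sigma(\Lambda,s)$ be $B$ without the Euler factors in a large finite set $\Sigma\ni p$. By \eqref{prim} and the classical evaluation of $\zeta$ and of quadratic $L$-series at positive integers of the right parity, $B^\Sigma(\Lambda,0)\in\Q^\times$. (For $n(\Lambda)=0$ a value $L(1,\chi)$ occurs, with $\chi$ odd.) The logarithmic derivative of $B^\Sigma$ at $0$ has a class $\eta(\Lambda)\in\R_{(p)}$ which is independent of $\Sigma$ and of the basis. The omitted factors are Laurent polynomials in $\ell^{-s}$ over $\Q$. Hence $C(\Lambda,\phi)\in\Q$ and
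\[
B'(\Lambda,\phi,0)\equiv C(\Lambda,\phi)\big(\alpha'(\Lambda,0)+\alpha(\Lambda,0)\eta(\Lambda)\big).
\]

Let $G=\GSpin(U_\Q)$, and let $K\subset G(\A_f^p)$ be a small level fixing $\phi$. On $\M_K$ over $\Zp$ we form the class of Section 3 for maps from $\Lambda$ to the special endomorphisms tensored with $\Zp$. We weight each connected component by the value of $\phi$ on the \'etale realization. Let $\hgt(\Lambda,\phi)\in\R_{(p)}$ be the height of the result.

This linear form in $\phi|_{X_\Lambda}$ is $G(\A_f^p)$-invariant. Indeed, Hecke translation preserves the metric and the compactified model of $\omega$ over $\Zp$, and changing a model at $\ell\ne p$ changes heights by an element of $\Q\log\ell$. By Witt's theorem $X_\Lambda$ is homogeneous or empty. So $\hgt(\Lambda,\cdot)$ is a multiple of $C(\Lambda,\cdot)$, and there is $\delta(\Lambda)\in\R_{(p)}$ with
\begin{equation}\label{delta}
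\hgt(\Lambda,\phi)\equiv C(\Lambda,\phi)\big(\alpha'(\Lambda,0)+\alpha(\Lambda,0)\eta(\Lambda)+\delta(\Lambda)\big)\qquad\text{for all }\phi .
\end{equation}
We put $\delta(\Lambda)=0$ if $X_\Lambda$ is empty. We have to show that $\delta(\Lambda)=0$ always.

\medskip\noindent{\bf Step 2. The initial cases.}
Let $t(\Lambda)=0$, $X_\Lambda\ne\emptyset$ and $n=n(\Lambda)$. Then $\Lambda$ is maximal at $p$, and by \eqref{prim} it embeds in $U_p$. So it embeds in $U_\Q$. Choose a maximal $\Z$-lattice $\Lambda_0$ with localization $\Lambda$. All maximal lattices in $U_\Q$ are isomorphic to $U$, so we may assume $\Lambda_0\subset U$. Let $L=\Lambda_0^\perp$, a maximal lattice.

Suppose that $n=0$ or that $L_\Q$ is exceptional. The class $[\cZ(\Lambda_0)]$ is horizontal at $p$ by the tangent space calculation in Lemma \ref{reduce}. For $n=0,1,2$ the algebra $C^+(L)\otimes\Zp$ is, respectively, the localized ring of integers of an imaginary quadratic field of discriminant $d$ prime to $p$, or $M_2(\Zp)$, or $M_2(\Zp)^2$. The module $C(U)\otimes\Zp$ is free over it. So, on a finite cover of the generic fibre, $A$ is prime-to-$p$ isogenous to $(E_1\times E_2)^{g/2}$. For $n=0$ the curve $E_1=E_2$ has complex multiplication by the maximal order. For $n=1$ it is the universal elliptic curve, and for $n=2$ we have the universal pair.

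The isogeny extends to semi-abelian models \cite[I.2.7]{FC} and identifies the Hodge bundles over $\Zp$. We apply Lemma \ref{hodge}, the Chowla--Selberg formula, and the formula of Bost and K\"uhn (\cite{Kue}, and \cite[\S7]{BKK} for the product). They give
\[
\frac{\hgt[\cZ(\Lambda_0)]}{B(\Lambda_0,0)}\equiv\frac{n+1}2\log(4\pi e^\gamma)-
\begin{cases}\dfrac{L'(0,\chi_d)}{L(0,\chi_d)}+\dfrac12\log|d|,&n=0,\\[3mm]
(n+1)\Big(\dfrac{\zeta'(-1)}{\zeta(-1)}+\dfrac12\Big),&n=1,2.\end{cases}
\]
Formula \eqref{local} holds at every prime with $d_p\ge1$. So, up to a constant and finitely many rational functions of $\ell^{-s/2}$ with $\ell\ne p$, the function $B(\Lambda_0,s)$ is
\begin{align*}
&(|d|/\pi)^{s/2}\,\Gamma(1+\tfrac s2)\,L(1+s,\chi_d)&&(n=0),\\
&\pi^{-s}\,\Gamma(2+s)\,\zeta(2+2s)&&(n=1),\\
&\pi^{-3s/2}\,\Gamma(2+s)\,\Gamma(2+\tfrac s2)\,\zeta(2+2s)\,\zeta(2+s)&&(n=2).
\end{align*}
By the functional equations, the logarithmic derivatives at $0$ are the values above. Hence $\delta(\Lambda)=0$.

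\medskip\noindent{\bf Step 3. The case $t(\Lambda)=0$.}
We use induction on $n$ and keep the notation of Step 2. We may assume that $n\ge1$ and that $L_\Q$ is not exceptional. Put
\[
F(0,0)=\psi_L'(0)-\hgt(\M_L),\qquad F(m,\mu)=\hgt\cZ(m,\mu)+\big(\psi_L\,b_L(m,\mu,\cdot)\big)'(0)\quad(m>0).
\]
For an integral weakly holomorphic form $f$, Lemma \ref{induction}, (B2) and (B3) give
\[
c(0,0)\hgt(\M_L)=\sum_{m>0,\,\mu}c(-m,\mu)\big(\hgt\cZ(m,\mu)+\vol(L)\,b_L'(m,\mu,0)\big).
\]
Also $f$ pairs to zero with the holomorphic form $E_L(\tau,0)$. Therefore $\sum_{m\ge0,\mu}c(-m,\mu)F(m,\mu)=0$. By (B1), for each linear map $\xi:\R_{(p)}\to\Q$, the numbers $\xi F(m,\mu)$ are the coefficients of a holomorphic modular form.

By Remark \ref{contract}, the components with $\mu$ in the $p$-part of $L^\vee/L$ form a $\Lambda$-modular family. By Lemmata \ref{Bpsi} and \ref{reduce}, $F(m,\mu)$ is a rational multiple of $\delta(\Lambda_{m,\mu})$ in $\R_{(p)}$ for $m>0$. By induction it vanishes if $t(\Lambda_{m,\mu})=0$. Proposition \ref{vanish} gives $\xi F(0,0)=0$ for all $\xi$, that is, $\delta(\Lambda)=0$.

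\medskip\noindent{\bf Step 4. Modularity of the error terms.}
Let now $\Lambda$ be any $\Zp$-lattice with $n=n(\Lambda)\ge1$. Fix an embedding $\iota$ into $U_\Q$, write $U_\Q=V\oplus\Lambda_\Q$, and assume that $V$ is not exceptional. Let $\varphi_V$ be a factorizable $\Q$-valued Schwartz function on $V\otimes\A_f^p$ with
\[
\varphi_V(0)=0.
\]
For $m>0$ let $J(m,s)$ be $-b_V(m,\varphi_V,s)$, with $|\det\Lambda|_p^{1/2}$ in place of the factor at $p$. By \eqref{fubini} it is $B^\Sigma(\Lambda_{m,\mu},s)/B^\Sigma(\Lambda,s)$ times a Laurent polynomial over $\Q$ in the $\ell^{-s}$, $\ell\ne p$. So $J(m)=J(m,0)$ is rational, and
\begin{equation}\label{J}
J'(m,0)\equiv J(m)\big(\eta(\Lambda_{m,\mu})-\eta(\Lambda)\big).
\end{equation}

\noindent\emph{Claim. For each linear map $\xi:\R_{(p)}\to\Q$, the family $\sum_{m>0}J(m)\,\xi\delta(\Lambda_{m,\mu})\,q^m$, $\mu\in D=\Lambda^\vee/\Lambda$, is $\Lambda$-modular.}

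\medskip
(a) \emph{The density at $p$.} The saturation of an embedding $\Lambda\to U_p\oplus H^s$ is an overlattice $\Lambda_I$, given by an isotropic subgroup $I\subset D$. Let $\beta_I(s)$ be the measure of the embeddings of type $I$. It is $|I|^{r+1-2k-2s}$ times \eqref{prim} for $\Lambda_I$ (and $1$ if $r=0$). By \eqref{fubini},
\begin{equation}\label{orbits}
\alpha(\Lambda_{m,\mu},s)=\sum_I\beta_I(s)\,w_I(m,\mu,s).
\end{equation}
Here $w_I$ vanishes for $\mu\notin I^\perp$. Otherwise it is $|\det\Lambda|_p^{-1/2}$ times the density of $m$ in the coset $\mu$ of the complement of $\Lambda_I$, a lattice with discriminant form $I^\perp/I$. For large $s$ every $I$ occurs, and \eqref{orbits} is an identity of Laurent polynomials in $p^{-s}$ over $\Q$. If $I$ does not occur for $s=0$, then $\beta_I(0)=0$.

\medskip
(b) \emph{For every $I$, the family $\sum_{m>0}J(m)\,w_I(m,\mu,0)\,q^m$ is $\Lambda$-modular.} View $\varphi_V$ as a function on the prime-to-$p$ part $D'$ of the discriminant form of a small lattice in $V$. As $U_p$ is split, $D\oplus D'$ has signature $n-2$ modulo $8$. Consider its Eisenstein series of weight $n/2+1$ with leading term $v^{s/2}\sum_{\nu\in I}\ee_\nu$. The Euler factors of its coefficients are series of Gauss sums which depend only on the local discriminant forms and on $n/2+s$. They can thus be computed from the lattices in (a). After pairing with $\varphi_V$ the leading term disappears, and the terms with $m>0$ at $s=0$ are a non-zero multiple of our family.

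By Remark \ref{contract} it suffices to see that this Eisenstein series is holomorphic in $\tau$ at $s=0$. For $m\le0$ the archimedean factor vanishes at $s=0$. The $L$-series in the Euler product can have a pole there, always simple, only in two cases:
\begin{itemize}
\item $n=2$, $\det V$ is a square, and $m=0$;
\item $n=1$, and either $m=0$ or a vector of norm $m$ would have a split complement.
\end{itemize}
In these cases $V$ is anisotropic at some $\ell\ne p$. Then $V_\ell$ has no non-zero vector of norm $m$, and the factor at $\ell$ vanishes at $s=0$. This proves (b).

\medskip
(c) \emph{Borcherds relations.} Let $\varphi_\Lambda$ be a $\Q$-valued Schwartz function on $\Lambda\otimes\A_f^p$. View $\varphi=\varphi_V\otimes\varphi_\Lambda$ as a function on the discriminant group of a lattice $MU$, $p\nmid M$. Choose a small level $K$ for this lattice, and let $\phi$ be a Schwartz function whose restriction to $X_\Lambda$ is the characteristic function of $K\iota$. Let $Y$ be the weighted class of $(\Lambda,\phi)$ on $\M_K$, and put $C=C(\Lambda,\phi)>0$. The generic fibre of $Y$ is a disjoint union of Shimura varieties for $V$. By \eqref{siegel}, those of type $I$ have total volume $C\beta_I(0)$.

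Intersect $Y$ with the weighted special divisor $\cZ(a,\varphi)$, $a>0$. We sort the result by the projection $\lambda\in\Lambda^\vee$ of the new special endomorphism $x$. The case $x=\lambda$ has weight zero, since $\varphi_V(0)=0$. So the intersection is proper in the generic fibre. It is the sum over $\lambda$ of the weighted classes of $(\Lambda_{m,\lambda},\phi\otimes\varphi)$, with $m=a-Q(\lambda)>0$. By \eqref{fubini},
\begin{equation}\label{C}
C(\Lambda_{m,\lambda},\phi\otimes\varphi)=C\,\varphi_\Lambda(\lambda)\,J(m).
\end{equation}

Pairing the holomorphic forms of weight $k$ for $MU$ with $\varphi$, we obtain a finite-dimensional space $\mathcal W$ of modular forms of level prime to $p$. Let $(c(a))_{a\ge0}$ be a finitely supported rational linear relation among the coefficients of the forms in $\mathcal W$. By (B1) there is a weakly holomorphic $f$ beginning with $\sum_{a\ge0}c(a)\varphi\,q^{-a}$. (We symmetrize $\varphi$ under $x\mapsto-x$, which affects nothing below.) As $\varphi(0)=0$, (B2) gives, after scaling, a rational function $\Psi$ on $\M_K$ with divisor $\sum_{a>0}c(a)\cZ(a,\varphi)$.

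Represent $Y$ by a cycle. The product of its vertical part with ${\rm div}\,\Psi$ is rationally equivalent to zero in the special fibre. It has height zero by Lemmata \ref{induction} and \ref{proper}. Applying Lemma \ref{induction} to the horizontal part, we get
\[
\sum_{a>0}c(a)\,\hgt\big(Y\cdot\cZ(a,\varphi)\big)+\frac12\int_{Y(\C)}\Phi(f)\,\Omega^n\equiv0 .
\]
On $Y(\C)$ the Siegel theta series of $U_\Q$ is the product of that of $V$ and the theta series of $\Lambda_\Q$. So $\Phi(f)$ restricts to the lift of the contraction of $f$ with the latter. By (B3), the mean value of $\frac12\Phi(f)$ on a Shimura variety of type $I$ is
\[
-\sum_{a>0}c(a)\sum_{Q(\lambda)<a}\varphi_\Lambda(\lambda)\,\big(J(m,\cdot)\,w_I(m,\lambda,\cdot)\big)'(0),\qquad m=a-Q(\lambda).
\]
Insert \eqref{delta} and \eqref{C}, and divide by $C$. This gives
\begin{equation}\label{relation}
\sum_{a>0}c(a)\sum_{Q(\lambda)<a}\varphi_\Lambda(\lambda)\,\mathcal G\big(a-Q(\lambda),\lambda\big)\equiv0,
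\end{equation}
where, with all functions of $s$ evaluated at $0$,
\begin{align*}
\mathcal G(m,\mu)&=J(m)\big(\alpha'+\alpha\eta+\delta\big)(\Lambda_{m,\mu})-\sum_I\beta_I\cdot(Jw_I)'(m,\mu)\\
&\equiv J(m)\,\delta(\Lambda_{m,\mu})+\sum_I\big(\beta_I'+\beta_I\,\eta(\Lambda)\big)\,J(m)\,w_I(m,\mu).
\end{align*}
The second line follows from \eqref{J} and \eqref{orbits}.

By \eqref{relation}, the series $\sum_\mu\big(\sum_{m>0}\xi\mathcal G(m,\mu)q^m\big)\theta_\mu(\tau,\varphi_\Lambda)$ satisfies all relations that define $\mathcal W$. So it lies in $\mathcal W$. As $\varphi_\Lambda$ was arbitrary, $\xi\mathcal G$ is $\Lambda$-modular. The factors $\beta_I'+\beta_I\eta(\Lambda)$ do not depend on $(m,\mu)$, so the Claim follows from (b).

\medskip\noindent{\bf Step 5. Induction on $t$.}
We treat all ranks simultaneously, the case $t=0$ being done. Let $\Lambda_1$ have $t(\Lambda_1)>0$ and $X_{\Lambda_1}\ne\emptyset$. Choose $x\in\Lambda_1$ with non-zero class in $\Rad_p(\Lambda_1)$, and a complementary submodule $\Lambda$. Then $t(\Lambda)=t(\Lambda_1)-1$, and $\Lambda_1=\Lambda_{m_1,\mu_1}$ for some index. As $n(\Lambda)\ge1$, the lattice $\Lambda$ embeds in $U_\Q$, with a complement $V$.

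We can arrange that $V$ is not exceptional. Only $n(\Lambda)\le2$ needs attention. Write $\Lambda=y^\perp\cap\Lambda_1$. Being complementary to $x$ is a $p$-adically open condition on $y$. For $\ell\ne p$ one has $V_\ell\cong V_{1,\ell}\oplus\Q_\ell y$, where $V_{1,\ell}$ is the complement of $\Lambda_1$. As $\Lambda_1$ has rank at least $9$, weak approximation lets us prescribe the square class of $Q(y)$ at one prime $\ell\ne p$. For $n(\Lambda)=2$ we make $\det V_\ell$ a non-square. For $n(\Lambda)=1$ we take $\ell$ such that the plane $V_{1,\ell}$ is anisotropic, and make $V_\ell$ anisotropic.

As $X_{\Lambda_1}\ne\emptyset$, the space $V\otimes\A_f^p$ contains a vector of norm $m_1$. Let $\varphi_V$ be the characteristic function of a factorizable compact open neighbourhood of it which does not contain $0$. Then $J(m_1)>0$. By the induction hypothesis, the family in the Claim satisfies the assumption of Proposition \ref{vanish}. So it vanishes for every $\xi$, and $\delta(\Lambda_1)=0$.
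\end{proof}

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Theorems A and B]
Embed $L$ primitively in some $U$, with complement $\Lambda$. Apply Theorem \ref{heights} to $\Lambda$ and to $\Lambda_{T,\mu}$, and use Lemmata \ref{Bpsi} and \ref{reduce}. If $Q$ is not integral on $\Lambda_{T,\mu}$, both sides of Theorem B are zero.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $L_\Q$ be non-exceptional, or let $L=M_2(\Z)$ and $m\ne0$. By Theorems A and B and \eqref{limits}, the heights contribute
\[
-\psi_L'(0)\,a(v,m,\mu,0)-\psi_L(0)\,b_L'(m,\mu,0)
\]
to $\wo^n\cdot\widehat Z(v,m,\mu)$. By Proposition \ref{green}, the Green function contributes
\[
\psi_L(0)\big(b_L'(m,\mu,0)-a'(v,m,\mu,0)\big).
\]
The sum is $-\psi_L'(0)a(v,m,\mu,0)-\psi_L(0)a'(v,m,\mu,0)$, which is the coefficient of $q^m\ee_\mu$ in $\mathbb E_L'(\tau,0)$.

The only exceptional maximal lattice with $n\ge2$ is $M_2(\Z)$. For its constant term the same expression follows from \eqref{Z0split}, Theorem A and Proposition \ref{const}.
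\end{proof}

\end{document}
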